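\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper, margin=2.7cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\LL{\mathbb{L}}
\def\M{\mathcal{M}}
\def\EE{\mathcal{E}}
\def\d{\,\mathrm{d}}
\def\1{\mathbf{1}}
\def\eps{\varepsilon}
\newcommand{\ap}[1]{\langle #1\rangle}
\DeclareMathOperator{\Av}{Av}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}

\title{Convergence to equilibrium of an open hard-sphere gas,
  uniformly in the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We consider a gas of hard spheres which obey Newton's laws in a convex
  domain and exchange particles with an equilibrium reservoir at its
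  boundary. No randomness acts in the interior. In the Boltzmann--Grad
  limit, for any mean free path, we show that the empirical measure
  approaches the Maxwellian in time average, within a time which does not
  depend on the number of particles. For the one-particle density this
  holds in a weighted total variation norm. The initial law is only
  required to have bounded entropy per particle. It need not be chaotic or
  close to equilibrium, and no solution of the Boltzmann equation is used.
  We also obtain a large deviation bound on arbitrarily long time
  intervals. The proof rests on an argument of Doeblin type, carried out
  one particle at a time, both forwards and backwards in time.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that a dilute gas of hard spheres,
started far from equilibrium and in contact with a reservoir only at its
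boundary, relaxes in a time which stays bounded as the number of particles
tends to infinity.

Our starting point is the work of Ca\~nizo, Cao, Evans and Yolda\c{s}
\cite{CCEY}. They use the theorems of Doeblin and Harris to obtain rates in
weighted total variation norms, for very rough data, for the linear BGK and
linear Boltzmann equations. These describe one particle in a medium which is
assumed to be at equilibrium everywhere. The method goes back to Bergmann
and Lebowitz \cite{BL55}, whose subject was the medium itself: a mechanical
system of many particles in contact with reservoirs. The law of such a system
also solves a linear kinetic equation, and for a fixed number of particles
Markov process methods apply to it; see for example \cite{GKI85}. However, a
minorisation condition asks that all particles forget their past at once, and
the natural ways of achieving this have probability exponentially small in
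their number. The resulting bounds are no better than recurrence times.

The usual route to a uniform statement passes through the nonlinear Boltzmann
equation. Lanford \cite{L75} derived it from chaotic data for short times;
see \cite{IP89} for a rare cloud in the vacuum and \cite{LB22} for a
stochastic wall. Deng, Hani and Ma \cite{DHM24,DHM25} extended the derivation,
in the whole space and on the torus, to any time interval on which a
sufficiently regular solution exists. For large data the global existence of
such a solution is not known, and the rates of convergence in
\cite{DV05,Lee26} assume a priori bounds. Weak solutions in a thermal vessel
converge by compactness \cite{AN97}, but they have not been derived from
Newton's laws, and on the torus their non-uniqueness has recently been
announced \cite{OAI26}. Unconditional long-time results for a confined gas
concern a tagged particle or small fluctuations at equilibrium
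\cite{BGS16,BGSS23a}, while large deviations are described for short times
\cite{BGSS23b}. Entropy methods have so far needed noise in the bulk
\cite{OVY93,R04}. Here we work directly with the deterministic collisions and
bypass the Boltzmann equation.

\medskip
We now give the model. Let $d\ge2$ and let $\Omega\subset\R^d$ be a bounded
convex open set with smooth boundary, outward normal $n$ and diameter $\ell$.
We normalise it so that $|\Omega|=1$ and $0\in\Omega$, and write
$\M(v):=(2\pi)^{-d/2}e^{-|v|^2/2}$. The spheres have diameter $\eps$, and the
activity of the reservoir is
\begin{equation}\label{eq:BG}
  \mu:=\kappa\,\eps^{1-d},\qquad \kappa>0\ \text{fixed}.
\end{equation}
This is the Boltzmann--Grad scaling. At equilibrium there are about $\mu$
particles, and the mean free path is of order $1/\kappa$.

A configuration is a finite set $X\subset\Omega\times\R^d$ whose positions are
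at distance at least $\eps$ from each other. Particles move in straight lines
and collide elastically. A particle is removed when its centre reaches
$\partial\Omega$. New particles arrive at $\partial\Omega$ as a Poisson
process of intensity $\mu\M(v)(v\cdot n)_-\d t\d S_x\d v$, and an arrival is
rejected if it overlaps a particle already present. The densities $F_N$ of the
$N$-particle configurations $Z_N=(x_i,v_i)_{i\le N}$ thus solve
\begin{multline*}
  \partial_tF_N+\sum_{i=1}^Nv_i\cdot\nabla_{x_i}F_N
  =\int_{\partial\Omega\times\R^d}F_{N+1}(Z_N,x,v)(v\cdot n)_+\d S_x\d v\\
  -\mu F_N\int_{\partial\Omega\times\R^d}
  \1_{\{|x-x_i|>\eps\ \forall i\}}\M(v)(v\cdot n)_-\d S_x\d v,
\end{multline*}
with elastic reflection at contact and $F_{N+1}(Z_N,x,v)=\mu\M(v)F_N(Z_N)$ for
$(x,v)$ incoming. The equilibrium is the Gibbs measure $\Gamma$, that is, the
Poisson process of intensity $\mu\M(v)\d x\d v$ conditioned on the absence of
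overlaps. We denote relative entropy by $H(\cdot\,|\,\cdot)$ and the
configuration at time $t$ by $X_t$, and set
\[
  \pi_t:=\frac1\mu\sum_{z\in X_t}\delta_z .
\]
The one-particle density $f_t$ is the density of $\E\pi_t$. We identify $\M$
with the probability measure $\M(v)\d x\d v$ on $\Omega\times\R^d$, write
$\ap{\pi,\varphi}:=\int\varphi\d\pi$, and call $\exp_k$ the $k$-fold iterated
exponential.

\begin{thm}[Convergence uniformly in the number of particles]\label{thm:main}
  Let $\kappa,K>0$. There is $C=C(\Omega,\kappa,K)$, and for each
  $\delta\in(0,1)$ there is $\eps_0=\eps_0(\Omega,\kappa,K,\delta)>0$, such
  that the following holds for all
  \[
    \eps\le\eps_0,\qquad T\ge\exp_4(C/\delta).
  \]
  If the initial law $F^{\mathrm{in}}$ satisfies
  $H(F^{\mathrm{in}}|\Gamma)\le K\mu$, then
  \begin{equation}\label{eq:main}
    \frac1T\int_0^T\E\,\big|\ap{\pi_t-\M,\varphi_t}\big|\d t\le\delta
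  \end{equation}
  for every measurable $\varphi=\varphi_t(x,v)$ with $|\varphi|\le1+|v|^2$. In
  particular,
  \begin{equation}\label{eq:TV}
    \frac1T\int_0^T\!\!\int_{\Omega\times\R^d}(1+|v|^2)\,|f_t-\M|\d x\d v\d t
    \le\delta .
  \end{equation}
\end{thm}

\begin{thm}[Large deviations on long time intervals]\label{thm:LD}
  For $K,\delta,\eps,T$ and $\varphi$ as in Theorem \ref{thm:main}, the gas
  started from $\Gamma$ satisfies
  \[
    \mathbb P\left(\frac1T\int_0^T\big|\ap{\pi_t-\M,\varphi_t}\big|\d t>\delta
    \right)\le e^{-K\mu}.
  \]
\end{thm}

Neither $\kappa$ nor $K$ has to be small, and $\eps_0$ does not depend on $T$,
so the limits $T\to\infty$ and $\eps\to0$ may be taken in either order or
together. The entropy condition holds for Lanford's initial law (the Poisson
process of intensity $\mu f_0$ conditioned on no overlap) for any $f_0$ of
finite mass, energy and entropy, with $K=1+\int f_0\log_+(f_0/\M)$. It also
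holds for $\Gamma$ conditioned on any event of probability at least
$e^{-K\mu}$. It is preserved by the evolution and by reversal of the
velocities, so it allows the strongly correlated states of Loschmidt's
objection. To our knowledge these are the first bounds on the relaxation of a
hard-sphere gas from macroscopically non-equilibrium states which are uniform
in the number of particles and need neither noise in the bulk nor a hypothesis
on the Boltzmann equation.

The results have three limitations. They concern most times, and not every
large time. The dependence on $\delta$ is explicit, but we expect it to be far
from optimal. Finally, the exchange of particles with the reservoir is used in
an essential way, and we do not treat a closed vessel.

\medskip
As in \cite{CCEY}, the proof combines a lower bound coming from one explicit
family of trajectories with an estimate on the moment $x\cdot v$. In our
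trajectories, which we call \emph{probes}, a fast particle from the reservoir
hits a particle of the gas, and both leave without touching anything else.
Given the past, a suitably weighted number of probes with target in a set is
at most proportional to the number of particles in that set. Given the future,
it is at least proportional to the \emph{Maxwellian} measure of the set,
because a probe leaves nothing behind. If the gas has a deficit the two
predictions disagree, and this uses up entropy at a rate proportional to
$\mu$. The moment $x\cdot v$ then excludes an excess.

The main difficulty is to show that there is room for probes. The gas may be
many mean free paths thick, and since we know nothing about its correlations
it could conceivably form an opaque screen. For typical Poisson obstacles this
does not happen \cite{BBS83}, but we must exclude it up to probability
$e^{-L\mu}$ with $L$ arbitrarily large. We do so by revealing the obstacles one
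at a time and applying the averaging lemma of \cite{GLPS88} to the probes which
are still unobstructed.

Three other ingredients have precedents. Pairing a forward with a backward
martingale is an idea of Lyons and Zheng \cite{LZ88}. The description of the
dynamics by non-touching clusters of trajectories is used in \cite{BGSS22}. The
monotonicity of $\sum x_i\cdot v_i$ in collisions is classical; see \cite{I89}.

Section \ref{sec:criterion} contains the abstract argument which takes the
place of Harris's Theorem. In Section \ref{sec:gas} we check its hypothesis
for hard spheres, up to an error which is estimated in Section
\ref{sec:visibility}. The theorems are proved in Section \ref{sec:conv}.

\section{A two-sided entropy criterion}\label{sec:criterion}

For probability measures $P,Q$, a function $\Psi$ and an event $S$ we have the
standard inequalities
\begin{equation}\label{eq:entropy}
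  \E_Q\Psi\le H(Q|P)+\log\E_Pe^\Psi,\qquad
  Q(S)\le\frac{H(Q|P)+\log2}{\log(1/P(S))}.
\end{equation}
Consider under $P$ a Markov chain $(X_k)$ driven by independent variables
$\zeta_k$, independent of $X_0$. By this we mean that $X_{k+1}$ is a function
of $\xi_k:=(X_k,\zeta_k)$.

\begin{hyp}[Two-sided condition]\label{hyp}
  There are $\alpha\in(0,1)$ and functions $U_k,A_k,B_k$ of $\xi_k$, for
  $0\le k<N$, such that
  \[
    U_k\le\alpha A_k+(1-\alpha)B_k,\qquad
    \E_P[e^{A_k}\mid X_k]\le1,\qquad \E_P[e^{B_k}\mid X_{k+1}]\le1 .
  \]
\end{hyp}

\begin{thm}\label{thm:criterion}
  Under Hypothesis \ref{hyp}, every probability measure $Q$ satisfies
  \[
    \sum_{k<N}\E_Q(U_k)_+\le H(Q|P)+N\log2 .
  \]
\end{thm}

\begin{proof}
  Fix $S\subset\{0,\dots,N-1\}$. Integrating out the last factor first gives
  $\E_P\prod_{k\in S}e^{A_k}\le1$. The variables $\xi_j$ with $j>k$ are
  functions of $X_{k+1}$ and of $(\zeta_j)_{j>k}$, and the latter family is
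  independent of $\xi_k$. So we may integrate out the first factor first to get
  $\E_P\prod_{k\in S}e^{B_k}\le1$. By H\"older's inequality
  $\E_P\exp\sum_{k\in S}U_k\le1$. Summing over $S$ gives
  $\E_P\exp\sum_k(U_k)_+\le2^N$, and we conclude by \eqref{eq:entropy}.
\end{proof}

We will use the following known facts. If $\xi$ is a Poisson process with
finite non-atomic intensity $\nu$, then
$\E\exp\sum_{z\in\xi}\psi(z)=\exp\int(e^\psi-1)\d\nu$. Also, for $\Psi\ge0$,
Mecke's formula \cite[Theorem 4.4]{LP18} states that
\begin{equation}\label{eq:Mecke}
  \E\sum_{S\subset\xi,\ |S|=j}\Psi(\xi\setminus S,S)
  =\frac1{j!}\,\E\int\Psi(\xi,\{z_1,\dots,z_j\})\,\nu(\mathrm dz_1)\cdots
  \nu(\mathrm dz_j).
\end{equation}

\begin{thm}[Averaging lemma \cite{GLPS88}]\label{thm:averaging}
  If $g_j\rightharpoonup g$ weakly in $L^2(\R^{2d})$, with supports in a fixed
  compact set, then $\int g_j(x-tv,v)\d v\to\int g(x-tv,v)\d v$ strongly in
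  $L^2([0,\tau]\times\R^d)$ for every $\tau>0$.
\end{thm}

\section{The hard-sphere gas}\label{sec:gas}

In Sections \ref{sec:gas} and \ref{sec:visibility}, constants called $C$ or
$C_i$ depend only on $\Omega$ and $\kappa$. The meaning of ``$\eps$ small'' may
depend on all numerical parameters other than $T$. We always assume that
$\eps\le1/2$ and $\mu\ge2$.

\subsection{The equilibrium process}

On a time interval $[0,T]$ we label each arrival by the position and velocity
it would have had at time $0$ under free flight. The initial particles and the
arrivals then form a finite subset $\xi$ of
\[
  \LL_T:=\{(x,v)\in\R^{2d}: x+tv\in\Omega\text{ for some }t\in[0,T]\}.
\]
Put $\lambda:=\M(v)\d x\d v$ and let $P^0_T$ be the Poisson law of intensity
$\mu\lambda$ on $\LL_T$. For the gas started from $\Gamma$, the law $P_T$ of
$\xi$ is $P^0_T$ conditioned on the initial particles not overlapping. This
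event contains the event that there are no initial particles, so
\begin{equation}\label{eq:dom}
  P_T\le e^{\mu}P_T^0 .
\end{equation}

Each point of $\xi$ has a \emph{trajectory} $y\colon I\to\overline\Omega$, where
$I\subset[0,T]$ is the closed interval during which it is present. For a
rejected arrival $I$ is a single instant. The family of trajectories is the
\emph{history} of $\xi$. It is well defined for almost every $\xi$, with
finitely many collisions, all binary and at distinct times. This follows from
the corresponding result for an isolated system \cite{A75}, applied between
consecutive boundary events; there are at most $2|\xi|$ of these, and absolute
continuity is preserved across them by Liouville's theorem. We say that two
trajectories \emph{touch} if they are within distance $\eps$ at some common
time.

\begin{lem}[Reversibility]\label{lem:reversal}
  Under $P_T$ the law of the history is invariant under $t\mapsto T-t$, with
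  reversal of the velocities. In particular $\Gamma$ is stationary.
\end{lem}

\begin{proof}
  Up to a constant, $P_T$ is the measure $\sum_j(\mu\lambda)^{\otimes j}/j!$
  restricted to data with no initial overlap. Split $\xi$ into the set $\xi^r$
  of rejected arrivals and the rest, $\xi^a$. Then $P_T$ is proportional to the
  product of two such measures, restricted by two conditions: $\xi^a$ produces
  no overlap and no rejection, and each point of $\xi^r$ arrives within $\eps$
  of a particle of $\xi^a$.

  Continue the particles of $\xi^a$ by free flight after their exit. By
  convexity they do not return. The map sending $\xi^a$ to its state at time
  $T$, with velocities reversed, is an involution of the set defined by the
  first condition. It preserves Lebesgue measure and kinetic energy, hence
  $\lambda^{\otimes j}$. The map $(t,x,v)\mapsto(T-t,x,v)$ preserves the
  intensity of arrivals, and turns the second condition into the same condition
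  for the reversed history.
\end{proof}

\subsection{Probes}

Fix $\eta\in(0,1/4)$. Choose $r_0\ge\eta/C$ and $1\le R\le C/\eta$ such that
\[
  D:=\{(x,v)\in\Omega\times\R^d:\operatorname{dist}(x,\partial\Omega)\ge r_0,\
  |v|\le R\}
\]
has $\lambda(D)\ge1-\eta$. We work on a short interval $[0,\tau]$ and write
$P:=P_\tau$, $P^0:=P^0_\tau$. The time $\tau\le1$ will be chosen in Lemma
\ref{lem:visibility}, subject to
\begin{equation}\label{eq:tau}
  R\tau\le r_0/2,\qquad V:=16\,\ell/\tau\ge8R .
\end{equation}
We take $\eps<\min\{r_0/2,\tau\}$. Let $\vartheta$ be the uniform probability
measure on
\[
  \Theta:=\Big\{\theta=(s,u,\omega)\in[\tfrac\tau3,\tfrac{2\tau}3]\times\R^d
  \times\mathbb S^{d-1}:\ V\le|u|\le2V,\ \
  \tfrac12\le\tfrac{u\cdot\omega}{|u|}\le\tfrac{\sqrt3}2\Big\},
\]
and put $W:=D\times\Theta$ and $m:=\lambda\otimes\vartheta$. The vectors
\[
  u_1:=u,\qquad u_2:=(u\cdot\omega)\omega,\qquad u_3:=u-u_2
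\]
all have length between $V/2$ and $2V$.

The \emph{probe} $w=(z,\theta)\in W$ is the pair formed by the \emph{target}
$z=(x,v)$ and the \emph{projectile} $z_*=(x-su-\eps\omega,\,v+u)$. On their own
these two particles collide inside $\Omega$ at time $s$, and come out with
velocities $v+u_2$ and $v+u_3$. Since $|v+u_i|\,\tau/3\ge V\tau/12>\ell$, the
projectile starts outside $\Omega$, and both particles have left by time
$\tau$. The map $\theta\mapsto z_*$ is injective with Jacobian
$\eps^{d-1}u\cdot\omega$, so by \eqref{eq:BG}
\begin{equation}\label{eq:a}
  \mu\lambda(\mathrm dz)\,\mu\lambda(\mathrm dz_*)=\mu\,a(w)\,m(\mathrm dw),
  \qquad a(w):=\kappa|\Theta|(u\cdot\omega)\M(v+u)\ge e^{-CV^2}.
\end{equation}
It is important that $a$ does not depend on $\eps$.

\begin{lem}[Shadow of a trajectory]\label{lem:shadow}
  Consider a finite measure on $3V$-Lipschitz paths $[0,\tau]\to\R^d$, under
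  which the position at time $t$ has density $\rho(t,\cdot)$. Let
  $y\colon[t_0,t_1]\to\R^d$ be Lipschitz, with $[t_0,t_1]\subset[0,\tau]$. The
  paths which come within distance $r$ of $y$ have measure at most
  \[
    \int_{B(y(t_0),2r)}\rho(t_0,x)\d x
    +\frac1r\int_{t_0}^{t_1}(3V+|\dot y(t)|)\int_{B(y(t),2r)}\rho(t,x)\d x\d t .
  \]
  In particular,
  \begin{equation}\label{eq:shadow}
    m\{w: w\text{ touches }y\}\le C\eps^{d-1}\Big(1+\int_{t_0}^{t_1}|\dot y|\d t\Big).
  \end{equation}
\end{lem}

\begin{proof}
  Such a path $\gamma$ is within $2r$ of $y$ at time $t_0$, or else
  $|\gamma-y|$ decreases from $2r$ to $r$. In the second case
  $\int(3V+|\dot y|)\1_{\{|\gamma-y|\le2r\}}\d t\ge r$. Integrating gives the
  first claim. For the second, extend both particles of a probe to $[0,\tau]$
  by free flight. Their speeds are at most $3V$. Each position is $x$ plus a
  vector depending only on $(t,v,\theta)$, so its density under $m$ is at most
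  $1$. Finally $V\tau=16\ell$.
\end{proof}

\subsection{A Doeblin condition for one particle at a time}

A probe is \emph{compatible} with $\xi$ if its two trajectories touch no
trajectory in the history of $\xi$. Compatibility of two probes is defined in
the same way. Let $Y(\xi)$ be the set of pairs of points of $\xi$ which form a
probe and which, in the history of $\xi$, touch no third trajectory. Let
$\xi^\circ$ be $\xi$ with all these pairs removed.

Adding a compatible probe, or removing an element of $Y(\xi)$, changes no
other trajectory. Hence, if $w=(z,\theta)$ is compatible with $\xi$,
\begin{equation}\label{eq:insert}
  \begin{gathered}
  Y(\xi\cup w)=Y(\xi)\cup\{w\},\qquad(\xi\cup w)^\circ=\xi^\circ,\\
  X_0(\xi\cup w)=X_0(\xi)\cup\{z\},\qquad X_\tau(\xi\cup w)=X_\tau(\xi).
  \end{gathered}
\end{equation}
Let $\chi_\xi(w_1,\dots,w_j)$ be the indicator that the $w_i$ are compatible
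with $\xi$ and with each other. Such probes create no initial overlap. So
\eqref{eq:Mecke}, applied to $2j$ points, and \eqref{eq:a} give
\begin{multline}\label{eq:switch}
  \E_P\sum_{Y'\subset Y(\xi)}\Psi(\xi\setminus Y',Y')\\
  =\E_P\sum_{j\ge0}\frac1{j!}\int_{W^j}\Psi(\xi,\{w_1,\dots,w_j\})\,\chi_\xi
  \prod_{i=1}^j\mu\,a(w_i)\,m(\mathrm dw_i)
\end{multline}
for all $\Psi\ge0$. We define the \emph{visibility} of $z\in D$ by
\[
  c(z,\xi):=\vartheta\{\theta:(z,\theta)\text{ is compatible with }\xi\},
\]
and note that $c(z,\xi)\le c(z,\xi^\circ)$. Given a threshold
$c_0\in(0,1/4)$, we put
\[
  \Delta(\xi):=\int_D\left(1-\frac{c(z,\xi)}{\max\{c(z,\xi^\circ),c_0\}}\right)
  \lambda(\mathrm dz)\in[0,1].
\]

\begin{lem}[Two-sided Doeblin condition]\label{lem:Doeblin}
  Let $p:=\eta c_0e^{-C_0V^2}$ with $C_0$ large enough, and
  $\alpha:=\frac{1+2\eta}{2+2\eta}$. For every measurable
  $\varphi\colon\Omega\times\R^d\to[0,1]$ there are functions $A,B$ of $\xi$
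  such that $\E_P[e^A\mid X_0]\le1$, $\E_P[e^B\mid X_\tau]\le1$ and
  \[
    \alpha A+(1-\alpha)B\ge\alpha p\mu\big(\ap{\M-\pi_0,\varphi}-4\eta-\Delta\big).
  \]
\end{lem}

\begin{proof}
  For $w=(z,\theta)$ we define
  \[
    g(w):=\frac{p\,\varphi(z)}{a(w)\max\{c(z,\xi^\circ),c_0\}},\qquad
    \nu(\mathrm dw):=\mu\,a(w)g(w)\,m(\mathrm dw).
  \]
  These depend on $\xi$ only through $\xi^\circ$, so they do not change when
  compatible probes are added. We take $C_0$ so large that $g\le\eta$, by
  \eqref{eq:a}. By \eqref{eq:shadow}, the probes which are incompatible with a
  given one have $\nu$-measure at most $C\mu\eps^{d-1}p/c_0$, and for $C_0$
  large this is also at most $\eta$. Let $G\ge0$ be any function of a
  configuration.

  \emph{Conditioning on the past.} We expand the product and use
  \eqref{eq:insert} and \eqref{eq:switch}:
  \[
    \E_P\Big[G(X_0)\prod_{w\in Y}(1+g(w))\Big]
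    =\E_P\sum_j\frac1{j!}\int G(X_0\cup\{z_1,\dots,z_j\})\,\chi_\xi\d\nu^{\otimes j}.
  \]
  Of the conditions in $\chi_\xi$ we keep only two: each $w_i$ is compatible
  with $\xi$, and $X_0\cup\{z_1,\dots,z_j\}$ has no overlap. Since
  $c(z,\xi)\le c(z,\xi^\circ)$, integration in $\theta_i$ leaves a measure
  bounded by $p\varphi(z_i)\mu\lambda(\mathrm dz_i)$. By \eqref{eq:Mecke} the
  result is at most $\E_P[G(X_0)\prod_{z\in X_0}(1+p\varphi(z))]$. As $G$ is
  arbitrary, $\E_P[e^A\mid X_0]\le1$ for
  \[
    A:=\sum_{w\in Y}\log(1+g(w))-p\mu\ap{\pi_0,\varphi}.
  \]

  \emph{Conditioning on the future.} Now we expand $1=\prod_{Y}((1-g)+g)$.
  Probes do not change $X_\tau$, so \eqref{eq:switch} gives
  \[
    \E_PG(X_\tau)=\E_P\Big[G(X_\tau)\,\mathcal Z\prod_{w\in Y}(1-g(w))\Big],
    \qquad\mathcal Z:=\sum_j\frac1{j!}\int\chi_\xi\d\nu^{\otimes j}.
  \]
  The probes compatible with $\xi$ have $\nu$-measure
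  \[
    \Lambda:=p\mu\int_D\varphi(z)\frac{c(z,\xi)}{\max\{c(z,\xi^\circ),c_0\}}
    \,\lambda(\mathrm dz).
  \]
  Choosing $w_1,w_2,\dots$ in turn, each choice excludes a measure at most
  $\eta$. Hence
  \[
    \mathcal Z\ge\sum_j\frac1{j!}\prod_{i=0}^{j-1}(\Lambda-i\eta)_+
    \ge(1+\eta)^{\Lambda/\eta}\ge e^{(1-\eta)\Lambda}.
  \]
  For the middle inequality, the sum is the value at $t=\eta$ of the Taylor
  polynomial of degree $\lceil\Lambda/\eta\rceil$ of $(1+t)^{\Lambda/\eta}$,
  whose next derivative is nonpositive. So $\E_P[e^B\mid X_\tau]\le1$ for
  \[
    B:=\sum_{w\in Y}\log(1-g(w))+(1-\eta)\Lambda .
  \]

  Finally, $(1+2\eta)\log(1+g)+\log(1-g)\ge2\eta g-2g^2\ge0$ for
  $0\le g\le\eta$. Therefore
  \[
    \alpha A+(1-\alpha)B=\alpha\Big(A+\frac B{1+2\eta}\Big)
    \ge\alpha\big((1-3\eta)\Lambda-p\mu\ap{\pi_0,\varphi}\big).
  \]
  The result follows from $\ap{\M,\varphi}-\eta-\Delta\le\Lambda/(p\mu)\le1$.
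\end{proof}

\section{Visibility}\label{sec:visibility}

We now show that $\Delta$ is small outside an event of probability
$e^{-L\mu}$, for any given $L\ge1$. Let
$\EE:=\sum_{(x,v)\in\xi}(1+|v|^2)$. This bounds the corresponding sum over
$X_t$ for all $t\in[0,\tau]$. Since
$\int_{\LL_\tau}e^{(1+|v|^2)/4}\d\lambda\le C$, \eqref{eq:dom} gives
$\E_Pe^{\EE/4}\le e^{C\mu}$. So for a suitable $C_1\ge1$,
\begin{equation}\label{eq:energy}
  P(\EE>E\mu)\le e^{-2L\mu},\qquad E:=C_1L .
\end{equation}

\subsection{Particles which collide}

Let $N_*$ be the number of arrivals in $[0,\tau]$, plus the number of initial
particles which collide during $[0,\tau]$.

\begin{lem}\label{lem:collide}
  For every $\beta\in(0,1)$,
  \[
    P(N_*>2\beta\mu,\ \EE\le E\mu)\le e^{C\mu}(CE\tau/\beta)^{\beta\mu/4}.
  \]
\end{lem}

\begin{proof}
  Put $j:=\lceil\beta\mu/4\rceil$. The number of arrivals is Poisson with mean
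  at most $C\tau\mu$, so it exceeds $\beta\mu$ with probability at most
  $(C\tau\mu)^j/j!$.

  Suppose that more than $\beta\mu$ initial particles collide. Select each
  point of $\xi$ independently with probability $1/2$, and keep the selected
  colliding initial particles whose first collision partner is not selected. On
  average a quarter of the colliding initial particles are kept. So there is a
  set $S$ of $j$ initial particles whose first partners lie outside $S$. Let
  $\xi'$ be $\xi\setminus S$ without the rejected arrivals. If $\EE\le E\mu$,
  then every ordering of $S$ belongs to $\mathcal S(\xi')$, defined as the set
  of $(z_1,\dots,z_j)\in(\Omega\times\R^d)^j$ such that
  $\xi'\cup\{z_1,\dots,z_j\}$ has $\EE\le E\mu$, has no overlap or rejection,
  and each $z_i$ has a first collision, with a particle of $\xi'$.

  We claim that $\lambda^{\otimes j}(\mathcal S(\xi'))\le(CE\tau)^j$. At the
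  cost of a factor $j!$, assume that the first collision times satisfy
  $t_1<\dots<t_j$. Up to time $t_i$, the particles of $\xi'$ move as in the
  history of $\xi'\cup\{z_1,\dots,z_{i-1}\}$. Call their velocities $v_k(t)$.
  Given $z_1,\dots,z_{i-1}$, the $z_i$ whose free flight first meets one of them
  during $[t,t+\mathrm dt]$ have $\lambda$-measure at most
  \[
    \eps^{d-1}\sum_k\int_{\R^d}\int_{\mathbb S^{d-1}}
    |(v-v_k(t))\cdot\omega|\,\M(v)\d\omega\d v\d t
    \le C\eps^{d-1}E\mu\d t\le CE\d t .
  \]
  We integrate in $z_j,\dots,z_1$, in this order. The ordered times fill a
  volume $\tau^j/j!$, which proves the claim.

  Summing over $S$ and over $\xi'\subset\xi\setminus S$, and using
  \eqref{eq:dom} and \eqref{eq:Mecke}, this case has probability at most
  \[
    e^\mu\,\frac{(CE\tau\mu)^j}{j!}\,\E_{P^0}2^{|\xi|}
    \le e^{C\mu}\frac{(CE\tau\mu)^j}{j!}.
  \]
  We conclude by $j!\ge(j/e)^j$, the statement being trivial if
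  $CE\tau\ge\beta$.
\end{proof}

\subsection{Particles in free flight}

We call an initial particle \emph{slow} if its speed is at most $V/8$. The
\emph{skeleton} of a probe is the set of three paths
\[
  t\mapsto x+tv+(t-s)u_i,\qquad t\in[0,\tau],\quad i=1,2,3.
\]
It does not depend on $\eps$. At each time, each particle of the probe is either
on the free flight $x+tv$ of the target or within $\eps$ of the skeleton. A
point $y\in\Omega\times\R^d$ \emph{obstructs} a probe if $y$ is slow and its
free flight on $[0,\tau]$ comes within $2\eps$ of the skeleton. We set
\[
  \sigma(z):=\vartheta\{\theta:\text{no point of }X_0\text{ obstructs }(z,\theta)\}.
\]
The obstructed sets have measures which may add up to order $\kappa E$, so a
union bound says nothing about $\sigma$. The next lemma is the key estimate.
Note that its constant $C$ does not depend on $\tau$ or $c_0$.

\begin{lem}[No opaque screens]\label{lem:screen}
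  For $\eps$ small,
  \[
    P\left(\EE\le E\mu,\ \ \lambda\{z\in D:\sigma(z)<c_0\}>
    \frac{CE}{\log(1/(2c_0))}\right)\le e^{-2L\mu}.
  \]
\end{lem}

\begin{proof}
  Put $c_1:=2c_0$.

  \emph{Step 1: a partition of $\Theta$.} For $h\colon W\to[0,1/c_1]$, let
  $\rho_h(t,\cdot)$ be the sum of the densities, under $hm$, of the positions
  of the three skeleton paths at time $t$. As in Lemma \ref{lem:shadow},
  $\rho_1\le3$ and $\rho_h\le3/c_1$. We claim that for each $\gamma>0$ there is
  a finite partition $(\Theta_l)$ of $\Theta$ into sets of positive measure such
  that
  \begin{equation}\label{eq:equi}
    \|\rho_h-\rho_1\|_{L^1([0,\tau]\times\R^d)}\le\gamma\tau
  \end{equation}
  whenever $h(z,\cdot)$ has average $1$ on $\Theta_l$ for all $z$ and $l$.

  If not, take partitions with mesh tending to zero and functions $h_j$
  violating \eqref{eq:equi}. Testing against continuous functions shows that
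  $h_j\rightharpoonup1$ weakly-$*$. The $i$-th path is the free flight of
  $(x-su_i,v+u_i)$. For fixed $\theta$ this is a translate of $z$, so its density
  under $h_jm$ is bounded by $1/c_1$ and supported in a fixed compact set. These
  densities therefore converge weakly in $L^2$ to the density under $m$. Theorem
  \ref{thm:averaging} gives $\rho_{h_j}\to\rho_1$ in $L^1$, a contradiction.

  We fix $L':=2L+2$, then $\gamma$ such that $\gamma L'e^{3L'/c_1}\le1/E$, and
  then the partition. None of these depends on $\eps$.

  \emph{Step 2: revealing the obstacles.} Under $P^0$, given their number
  $N\le E\mu$, the initial particles $y_1,\dots,y_N$ are independent with law
  $\lambda$ on $\Omega\times\R^d$. Let $S_k\subset W$ be the set of probes
  obstructed by none of $y_1,\dots,y_k$. Let $\sigma_k(z,l)$ be the proportion
  of $\theta\in\Theta_l$ with $(z,\theta)\in S_k$. For $\theta\in\Theta_l$ define
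  \[
    h_k(z,\theta):=
    \begin{cases}
      \1_{S_k}(z,\theta)/\sigma_k(z,l)&\text{if }\sigma_k(z,l)\ge c_1,\\
      1&\text{otherwise}.
    \end{cases}
  \]
  Then \eqref{eq:equi} applies to $h_k$. We follow the quantity
  \[
    \Phi_k:=\int_D\sum_l\vartheta(\Theta_l)\,\psi(\sigma_k(z,l))\,\lambda(\mathrm dz),
    \qquad\psi(r):=\log\frac1{\max\{r,c_1\}},
  \]
  which starts at $\Phi_0=0$. If $r'\le r<c_1$ then $\psi(r')=\psi(r)$. If
  $r'\le r$ and $r\ge c_1$, then
  \[
    \psi(r')-\psi(r)\le\frac{r-r'}r+\frac{(r-r')^2}{c_1^2}.
  \]
  Writing $q(z,y):=\vartheta\{\theta:y\text{ obstructs }(z,\theta)\}$, we get
  \begin{equation}\label{eq:increment}
    \Phi_{k+1}-\Phi_k\le(h_km)\{w:y_{k+1}\text{ obstructs }w\}
    +\frac{\int_Dq(z,y_{k+1})^2\,\lambda(\mathrm dz)}{c_1^2\min_l\vartheta(\Theta_l)}.
  \end{equation}

  \emph{Step 3: the quadratic term.} Let $y$ be slow, with velocity $v_y$ and
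  free flight $y(t)$. If $y(t)$ comes within $2\eps$ of the $i$-th path, then
  the vector $y(s)-x-sv$ is within $2\eps$ of the line $\R(u_i+v-v_y)$. Given
  $s$ and $|u_i|$, the direction of $u_i$ is uniform. Since
  $|v-v_y|\le V/4\le|u_i|/2$, the direction of $u_i+v-v_y$ has a density bounded
  by $C$. Hence
  \[
    q(z,y)\le\frac C\tau\int_{\tau/3}^{2\tau/3}
    \min\Big\{1,\frac\eps{|y(s)-x-sv|}\Big\}^{d-1}\d s .
  \]
  By Jensen's inequality and $2d-2\ge d$, integration in $x$ gives
  $\int_Dq^2\d\lambda\le C\eps^d\log(1/\eps)$. As $N\le E\kappa\eps^{1-d}$, the
  last terms in \eqref{eq:increment} add up to at most $1$ for $\eps$ small.

  \emph{Step 4: the linear term.} Let $e_k(y)$ be the average of
  $|\rho_{h_k}-\rho_1|$ over the tube
  $\{(t,x):0\le t\le\tau,\ |x-y(t)|\le4\eps\}$. We apply Lemma \ref{lem:shadow}
  with $r=2\eps$. Using $\rho_1\le3$, $V\tau=16\ell$ and $\eps\le c_1$, we find
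  \[
    (h_km)\{w:y\text{ obstructs }w\}\le C\eps^{d-1}(1+e_k(y)).
  \]
  We have $0\le e_k\le3/c_1$, and $\int_{\Omega\times\R^d}e_k\d\lambda\le\gamma$
  by \eqref{eq:equi}. The function $e_k$ is determined by $y_1,\dots,y_k$, so
  \[
    \E_{P^0}\big[e^{L'e_k(y_{k+1})}\mid N,y_1,\dots,y_k\big]
    \le1+\gamma L'e^{3L'/c_1}\le e^{1/E}.
  \]
  By Markov's inequality and \eqref{eq:dom}, the event that $N\le E\mu$ and
  $\sum_ke_k(y_{k+1})>\mu$ has $P$-probability at most
  $e^{(2-L')\mu}=e^{-2L\mu}$.

  If $N\le E\mu$ and this event does not occur, summing \eqref{eq:increment}
  gives $\Phi_N\le C\eps^{d-1}(N+\mu)+1\le CE$. On the other hand, if
  $\sigma(z)<c_1/2$, the cells with $\sigma_N(z,l)<c_1$ have total measure at
  least $1/2$. Thus $\Phi_N\ge\frac12\log(1/c_1)\,\lambda\{\sigma<c_0\}$, and the
  lemma follows.
\end{proof}

\begin{lem}[Visibility]\label{lem:visibility}
  Let $c_0:=\exp(-C_2L/\eta)$ and $\tau:=1/\exp_2(C_3L/\eta)$, with $C_2$ and
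  then $C_3$ large enough. Then \eqref{eq:tau} holds and, for $\eps$ small,
  \[
    P(\Delta>2\eta)\le e^{-L\mu}.
  \]
\end{lem}

\begin{proof}
  Call a point of $\xi$ \emph{regular} if it is a slow initial particle which
  does not collide, and \emph{irregular} otherwise. There are at most
  $N_*+64\EE/V^2$ irregular points. Let $b(z):=1$ if the free flight of $z$
  touches the trajectory of a regular point. Otherwise, let $b(z)$ be the
  $\vartheta$-measure of the $\theta$ for which $(z,\theta)$ touches the
  trajectory of an irregular point.

  A regular point of velocity $v_y$ is touched by the free flights of a set of
  $z$ of measure at most $C\eps^{d-1}\tau(1+|v_y|)$. Summing this over regular
  points and \eqref{eq:shadow} over irregular ones, we obtain
  \[
    \int_Db\d\lambda\le C\eps^{d-1}(N_*+\tau\EE).
  \]
  By the definition of the skeleton, $c(z,\xi)\ge\sigma(z)-b(z)$. Also
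  $c(z,\xi)\ge c(z,\xi^\circ)-b(z)$, since the points of
  $\xi\setminus\xi^\circ$ are irregular. So wherever $\sigma(z)\ge c_0$ we have
  $\max\{c(z,\xi^\circ),c_0\}-c(z,\xi)\le b(z)$, and
  \[
    \Delta\le\lambda\{z\in D:\sigma(z)<c_0\}+\frac{C_4(N_*+\tau\EE)}{c_0\,\mu},
    \qquad C_4\ge1 .
  \]
  We choose $C_2$ so that the threshold in Lemma \ref{lem:screen} is at most
  $\eta$, and put $\beta:=\eta c_0/(3C_4)$. For $C_3$ large, \eqref{eq:tau}
  holds, $\tau E\le\beta$, and the bound in Lemma \ref{lem:collide} is at most
  $e^{-2L\mu}$. Recalling \eqref{eq:energy}, we have $\Delta\le2\eta$ outside an
  event of probability $3e^{-2L\mu}\le e^{-L\mu}$.
\end{proof}

\section{Convergence to equilibrium}\label{sec:conv}

From now on constants may also depend on $K$. We let $Q$ be \emph{any} law for
the initial particles and the arrivals on $[0,T]$ such that
\begin{equation}\label{eq:Q}
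  H(Q|P_T)\le K\mu,
\end{equation}
and for a process $(Z_t)$ we write
$\Av Z:=\frac1T\int_0^T\E_QZ_t\d t$.

\subsection{The lower bound}

\begin{lem}\label{lem:lower}
  Let $\eta\in(0,1/4)$. For $\eps$ small, $T\ge\exp_3(C/\eta^2)$ and every
  measurable $\varphi=\varphi_t(x,v)$ with values in $[0,1]$,
  \[
    \Av\ap{\M-\pi,\varphi}_+\le8\eta .
  \]
\end{lem}

\begin{proof}
  Take $L:=(K+1)/\eta$, then $c_0,\tau$ from Lemma \ref{lem:visibility} and $p$
  from Lemma \ref{lem:Doeblin}. Thus $1/p\le\exp_3(C/\eta^2)$. For
  $t_0\in[0,\tau)$ let $t_k:=t_0+k\tau$ and $N:=\lfloor T/\tau\rfloor-1$. For
  $k<N$ let $\xi_k$ consist of $X_{t_k}$ and the arrivals during
  $(t_k,t_{k+1}]$. By Lemma \ref{lem:reversal}, under $P_T$ each $\xi_k$ has law
  $P$ after a shift in time. Lemma \ref{lem:Doeblin} therefore gives Hypothesis
  \ref{hyp} with
  \[
    U_k:=\alpha p\mu\big(\ap{\M-\pi_{t_k},\varphi_{t_k}}-4\eta-\Delta(\xi_k)\big).
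  \]
  By \eqref{eq:entropy} and Lemma \ref{lem:visibility} we have
  $Q(\Delta(\xi_k)>2\eta)\le\eta$, so $\E_Q\Delta(\xi_k)\le3\eta$. As
  $\alpha\ge1/2$, Theorem \ref{thm:criterion} yields
  \[
    \sum_{k<N}\E_Q\ap{\M-\pi_{t_k},\varphi_{t_k}}_+
    \le7\eta N+\frac{2(K\mu+N\log2)}{p\mu}.
  \]
  We integrate in $t_0$. This covers $[0,T]$ except for an interval of length at
  most $2\tau$, on which the integrand is at most $1$. Hence
  \[
    \Av\ap{\M-\pi,\varphi}_+\le7\eta+\frac{2K}{pT}+\frac{2\log2}{p\mu}+\frac2T.
  \]
  Since $p$ does not depend on $\eps$, the result follows.
\end{proof}

\subsection{The upper bound}

\begin{lem}[Lyapunov estimate]\label{lem:virial}
  For $T\ge1$ we have $\Av\ap{\pi-\M,|v|^2}\le C/\sqrt T$.
\end{lem}

\begin{proof}
  Let $I(X):=\sum_{(x,v)\in X}x\cdot v$. During free flight its derivative is
  $\sum|v|^2$. In a collision between particles $i$ and $j$ it jumps by
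  $(x_i-x_j)\cdot(v_i'-v_i)=\eps|v_i'-v_i|\ge0$. Therefore
  \begin{equation}\label{eq:virial}
    \mu\int_0^T\ap{\pi_t,|v|^2}\d t\le I(X_T)-I(X_0)+J^{\mathrm{in}}+J^{\mathrm{out}},
  \end{equation}
  where $J^{\mathrm{in}}$ is the sum of $-x\cdot v$ over the accepted arrivals
  and $J^{\mathrm{out}}$ is the sum of $x\cdot v$ over the exits, with
  $x\in\partial\Omega$ the point of crossing.

  Under $P_T$ the accepted arrivals have predictable intensity
  $\mu\M(v)(v\cdot n)_-$ on the part of $\partial\Omega$ which is not within
  $\eps$ of a particle. For $q\in(0,1]$ and $x\in\partial\Omega$,
  \[
    \int_{\R^d}(e^{-qx\cdot v}-1)\M(v)(v\cdot n)_-\d v\le\frac q2\,x\cdot n+Cq^2 .
  \]
  The right hand side is nonnegative by convexity, and
  $\int_{\partial\Omega}x\cdot n\d S=d$. The exponential supermartingale of this
  point process then gives
  \[
    \log\E_{P_T}e^{qJ^{\mathrm{in}}}\le\mu T\big(qd/2+Cq^2\big).
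  \]
  By Lemma \ref{lem:reversal} the same holds for $J^{\mathrm{out}}$. Using
  \eqref{eq:entropy} with $q=T^{-1/2}$,
  \[
    \E_Q(J^{\mathrm{in}}+J^{\mathrm{out}})\le\mu\big(dT+C\sqrt T\big).
  \]
  Also $\E_\Gamma e^{|I|}\le e^{C\mu}$ by \eqref{eq:dom}, so
  $\E_Q|I(X_t)|\le C\mu$ for each $t$. We insert these bounds in
  \eqref{eq:virial} and use $\ap{\M,|v|^2}=d$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:LD}]
  Let $\eta,\eps,T$ be as in Lemma \ref{lem:lower}, and suppose first that
  $0\le\varphi\le1+|v|^2$. We apply that lemma to
  $\min\{\sqrt\eta\,\varphi,1\}$. Since
  $\ap{\M,(\varphi-\eta^{-1/2})_+}\le C\sqrt\eta$, we get
  \begin{equation}\label{eq:lower2}
    \Av\ap{\M-\pi,\varphi}_+\le C\sqrt\eta .
  \end{equation}
  If $0\le\varphi\le|v|^2$, then
  \[
    |\ap{\pi-\M,\varphi}|\le\ap{\pi-\M,|v|^2}+\ap{\M-\pi,|v|^2-\varphi}_+
    +2\ap{\M-\pi,\varphi}_+ .
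  \]
  So Lemma \ref{lem:virial} and \eqref{eq:lower2} give
  $\Av|\ap{\pi-\M,\varphi}|\le C\sqrt\eta$ in this case.

  It remains to deal with very small velocities. For $r\in(0,1)$ the set
  $\{|v|<r\}$ has $\M$-measure at most $r$. By \eqref{eq:dom}, the number $N_r$
  of particles in it satisfies $\E_\Gamma\,r^{-N_r}\le e^{2\mu}$, and
  \eqref{eq:entropy} gives
  \[
    \E_Q\,\pi_t\{|v|<r\}\le\frac{K+2}{\log(1/r)}\qquad\text{for all }t .
  \]
  On $\{|v|\ge r\}$ we have $1+|v|^2\le2|v|^2/r^2$. We split a general $\varphi$
  with $|\varphi|\le1+|v|^2$ according to its sign and to whether $|v|<r$. Taking
  $r:=\eta^{1/8}$, we obtain
  \[
    \Av|\ap{\pi-\M,\varphi}|\le\frac{C\sqrt\eta}{r^2}+\frac C{\log(1/r)}
    \le\frac{C}{\log(1/\eta)}.
  \]
  Now choose $\eta:=e^{-C/\delta}$. After enlarging $C$, we have shown that
  \begin{equation}\label{eq:final}
    \Av|\ap{\pi-\M,\varphi}|\le\delta
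  \end{equation}
  for all $T\ge\exp_4(C/\delta)$, all $\eps\le\eps_0(\Omega,\kappa,K,\delta)$ and
  all $Q$ satisfying \eqref{eq:Q}.

  For Theorem \ref{thm:main}, let $Q$ be the law of the gas started from
  $F^{\mathrm{in}}$. Then $H(Q|P_T)=H(F^{\mathrm{in}}|\Gamma)$, and
  \eqref{eq:final} is \eqref{eq:main}. The choice
  $\varphi_t=(1+|v|^2)\operatorname{sign}(f_t-\M)$ gives \eqref{eq:TV}.

  For Theorem \ref{thm:LD}, let $S$ be the event in its statement. If
  $P_T(S)>e^{-K\mu}$, then $Q:=P_T(\,\cdot\mid S)$ satisfies \eqref{eq:Q} but
  not \eqref{eq:final}, which is a contradiction.
\end{proof}

\end{document}
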